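\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage[hyphens]{url}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\V}{\mathrm{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
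\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Slicing on the source and global N\'eron--Popescu desingularization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every regular Noetherian scheme over a perfect field is a limit of smooth schemes along affine transition maps. More generally, we extend Popescu's theorem on regular ring maps to non-affine schemes, and to rings with an action of a reductive group in characteristic zero. Both results come from a slicing criterion for ind-smoothness in which one cuts by an element of the algebra instead of an element of the base.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results}
The usual bridge from smooth varieties to general regular rings is the desingularization theorem of Popescu. Recall that a morphism of Noetherian schemes is \emph{regular} if it is flat with geometrically regular fibers, and that an algebra is \emph{ind-smooth} if it is a filtered colimit of smooth algebras.

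\begin{theorem}[{\cite[Theorem 1.8]{popescu}}; {\cite[\texttt{07GC}]{stacks}}]\label{popescu}
Every regular map of Noetherian rings is ind-smooth.
\end{theorem}

This is a theorem about rings, and on a scheme it can be applied one affine open at a time. The smooth algebras that it produces on different opens are not canonical, have unrelated dimensions, and do not glue. On the other hand, Noetherian approximation \cite[Theorem C.9]{tt} writes a whole scheme as a limit of schemes of finite type, but says nothing about their singularities. It is a basic question whether both can be had at once: is a regular scheme a limit of smooth ones? To our knowledge this has been open, even for separated schemes over $\mathbb{Q}$. We answer it affirmatively:

\begin{theorem}\label{main-global}
Let $\pi\colon Y\to X$ be a regular morphism of Noetherian schemes. Assume one of the following:
\begin{enumerate}[(a)]
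\item $X$ is regular;
\item both $X$ and $Y$ have an ample family of line bundles.
\end{enumerate}
Then $Y$ is the limit of a cofiltered system of smooth $X$-schemes of finite type with affine transition maps.
\end{theorem}

Here, having an \emph{ample family} means being covered by finitely many affine opens, each of which is the nonvanishing locus of a section of a line bundle. This holds for all quasi-projective schemes over Noetherian rings. No separatedness or excellence is assumed in either case.

\begin{corollary}\label{main-corollary}
Let $Y$ be a regular Noetherian scheme over a perfect field $k$. Then $Y$ is a cofiltered limit of smooth $k$-schemes of finite type with affine transition maps. In particular, every $k$-morphism from $Y$ to a $k$-scheme of finite type factors through a smooth one.
\end{corollary}

Gluing over an ample family amounts to keeping track of a torus action, so one is led to ask for an equivariant form of Theorem \ref{popescu}. We obtain one for all reductive groups in characteristic zero, with no condition on the stabilizers.

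\begin{theorem}\label{main-equivariant}
Let $G$ be a reductive group, possibly disconnected, over a field $k$ of characteristic $0$. Let $R\to\Lambda$ be a regular $G$-equivariant map of Noetherian $k$-algebras with $G$-action, and assume that $R^G$ is excellent. Then $\Lambda$ is a filtered colimit, along equivariant maps, of smooth $R$-algebras with $G$-action.
\end{theorem}

The assumption on $R^G$ holds when $R$ is of finite type over $k$. The case $R=k$ says that a regular Noetherian ring with $G$-action is a colimit of coordinate rings of smooth affine $G$-varieties. The closest earlier results are the equivariant forms of Artin approximation \cite{bm,ahr}. Note that Theorem \ref{main-equivariant} does not follow by applying Theorem \ref{popescu} to $R^G\to\Lambda^G$, which is usually not regular.

Our method comes from the slicing criterion of Tang \cite[Theorem 1.2]{tang}: for $r\in R$, a flat $R$-algebra $\Lambda$ is ind-smooth as soon as $\Lambda[1/r]$ is ind-smooth over $R[1/r]$ and $\Lambda/r\Lambda$ is ind-smooth over $R/r$. He lifts a solution on the closed slice by an affine blowup that is insensitive to zerodivisors, and then merges it with a solution on the open slice by a desingularization lemma. No Noetherian hypothesis is needed. This matters for us, since the homogeneous coordinate ring of a Noetherian scheme need not be Noetherian. However, over a field there is nothing to slice in the base. We therefore carry out the same plan for an element of $\Lambda$. With the group action omitted, the outcome is as follows.

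\begin{theorem}[Corollary \ref{slicing-corollary}]\label{main-slicing}
A ring map $R\to\Lambda$ is ind-smooth in each of the following cases:
\begin{itemize}
\item there are $s_1,\ldots,s_n\in\Lambda$ generating the unit ideal such that every $\Lambda[1/s_i]$ is ind-smooth over $R$;
\item there is an $s\in\Lambda$ such that $\Lambda$ has bounded $s^\infty$-torsion, and both $\Lambda[1/s]$ and the $s$-adic completion of $\Lambda$ are ind-smooth over $R$.
\end{itemize}
\end{theorem}

\begin{remark}[Sources of the ingredients]
Lemmas \ref{lifting-lemma} and \ref{desing-lemma} are modeled on \cite[\S 3.2, \S 3.3]{tang}, which in turn follow \cite[\texttt{07CP}, \texttt{07CR}]{stacks}. Tang's blowup is an animated ring. We need only a classical stand-in for it, which like his is given by equations and involves no saturation. The Newton substitution in Lemma \ref{desing-lemma} goes back to Tougeron \cite{tougeron}, and the device in Lemma \ref{smooth-presentation} is due to Elkik \cite{elkik}. A desingularization lemma for an element not coming from the base is also used, for valuation rings, in \cite{popescu-valuation}. Theorem \ref{popescu} is an input to our proofs; we do not reprove it.
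\end{remark}

\begin{remark}[What is not covered]
We do not know whether Theorem \ref{main-global} holds when neither (a) nor (b) does. Nor do we know whether Theorem \ref{main-equivariant} holds for nonreductive groups, in positive characteristic, or without excellence.
\end{remark}

\subsection{Conventions}
Rings are commutative and classical. For an element $s$ of a ring, $\D(s)$ and $\V(s)$ denote its nonvanishing and vanishing loci in the spectrum. For a section $s$ of a line bundle on $Y$, we write $Y_s$ for its nonvanishing locus.

Throughout, $G$ is a group scheme over a ring $k$, of one of two kinds:
\begin{itemize}
\item[(T)] $k=\Z$ and $G=\Gm^n$ with $n\ge0$, so that an action of $G$ is a $\Z^n$-grading;
\item[(R)] $k$ is a field of characteristic $0$ and $G$ is reductive.
\end{itemize}
A \emph{$G$-module} is a comodule over $\O(G)$, a \emph{representation} is a $G$-module that is finite free over $k$, and a \emph{$G$-ring} is a $k$-algebra in $G$-modules. We fix a $G$-ring $R$. By an \emph{algebra} we mean a $G$-ring with an equivariant map from $R$, and maps of algebras are equivariant. Smoothness and finite presentation refer to the underlying ring map from $R$. From now on, \emph{ind-smooth} means a filtered colimit of smooth algebras in this equivariant sense.

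\section{Equivariant ring theory}

\subsection{Recollection on group actions}
In both cases $G$ is smooth, taking invariants is exact, and every finite subset of a $G$-module lies in the image of a representation. It follows that an equivariant module over a $G$-ring which is finite projective as a module is projective among equivariant modules. The following language lets us write equivariant constructions as ordinary equations.

\begin{definition}[Vectors]
Let $A$ be a $G$-ring and $E$ be a representation. A \emph{vector of type $E$} in $A$ is an element $y\in(A\otimes_kE)^G$. Its \emph{entries} are its coordinates in a basis of $E$; they generate a $G$-stable ideal $(y)$. A \emph{matrix} is a vector of type $\Hom(E,E')$. A \emph{semi-invariant} is a vector whose type has rank one, and we identify it with its entry. To \emph{adjoin a vector $x$ of variables} of type $E$ is to form $A[x]=A\otimes_k\Sym(E^\vee)$.
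\end{definition}

The product of a vector with a matrix or a semi-invariant is a vector of the evident type. We mostly leave the types implicit, as they are determined by the equations. We use the following consequences of exactness without comment:
\begin{itemize}
\item vectors lift along surjections of $G$-rings;
\item a vector with entries in $(y)$ has the form $My$ for a matrix $M$;
\item for a semi-invariant $s$, a vector in $A[1/s]$ has the form $\xi/s^m$ for a vector $\xi$ in $A$.
\end{itemize}
The finitely presented algebras are those of the form $R[x]/(g)$ for vectors $x$ and $g$. They are compact objects, and every algebra is a filtered colimit of them.

The next lemma is needed only for Theorem \ref{main-equivariant}.

\begin{lemma}\label{invariant-theory}
In case \textup{(R)}, let $\Lambda$ be a Noetherian $G$-ring and $\O=\Lambda^G$.
\begin{enumerate}
\item The ring $\O$ is Noetherian, $\Lambda$ is of finite type over $\O$, and $(\Lambda\otimes_kE)^G$ is a finite $\O$-module for every representation $E$. For every ring map $\O\to\O'$ we have $(\Lambda\otimes_\O\O')^G=\O'$.
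\item Suppose that $(\O,\fm)$ is local. Then $\Lambda$ has a largest proper $G$-stable ideal $\fn$. It contains $\fm$ and satisfies $\bigcap_j\fn^j=0$. The category of equivariant modules over $\Lambda/\fn$ is semisimple.
\end{enumerate}
\end{lemma}

\begin{proof}
\begin{enumerate}
\item That $\Lambda$ is of finite type over $\O$ is \cite[Theorem A.1]{ahr}, applied to the good moduli space $[\Spec(\Lambda)/G]\to\Spec(\O)$. The other claims are the classical consequences of the Reynolds operator.
\item The invariants of a proper stable ideal lie in $\fm$. By exactness the same holds for the sum $\fn$ of all such ideals, so $\fn$ is proper. It contains the proper stable ideal $\fm\Lambda$. The ideal $N=\bigcap_j\fn^j$ satisfies $\fn N=N$, so its annihilator is a stable ideal comaximal with $\fn$; hence $N=0$.

The Fitting ideals of a finite equivariant $\Lambda/\fn$-module are stable, so each is $0$ or $(1)$, and the module is projective. Thus short exact sequences of finite equivariant modules split, and these modules are semisimple. Every equivariant module is a sum of finite ones. \qedhere
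\end{enumerate}
\end{proof}

\subsection{Ind-smoothness along a subset}
An algebra $\Lambda$ is ind-smooth if and only if every map to it from a finitely presented algebra factors through a smooth algebra; the proof of \cite[\texttt{07C3}]{stacks} applies unchanged. In particular, retracts of ind-smooth algebras are ind-smooth. Ind-smoothness is also stable under base change and composition. We need a localized version of the factorization property.

\begin{definition}
Let $\Lambda$ be an algebra and $T\subseteq\Spec(\Lambda)$ be a subset. A factorization $A\to B\to\Lambda$ is \emph{smooth along $T$} if $B$ is finitely presented and is smooth over $R$ at the image of every point of $T$. We call $\Lambda$ \emph{ind-smooth along $T$} if every map $A\to\Lambda$ from a finitely presented algebra has such a factorization.
\end{definition}

\begin{lemma}\label{shrinking}
Let $A\to\Lambda$ be a map from a finitely presented algebra, and let $s_1,\ldots,s_n\in A$ be semi-invariants. If $\Lambda$ is ind-smooth along $\bigcup_i\D(s_i)$, then there is a factorization $A\to B\to\Lambda$ with $B$ finitely presented and every $B[1/s_i]$ smooth. In particular, an algebra that is ind-smooth along its whole spectrum is ind-smooth.
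\end{lemma}

\begin{proof}
Take $A\to C\to\Lambda$ smooth along $\bigcup_i\D(s_i)$. The radical ideal $\mathfrak h\subseteq C$ of the nonsmooth locus is $G$-stable, because $G$ is smooth. For some $N\ge1$, every $s_i^N$ lies in $\mathfrak h\Lambda$. So there are a vector $h$ with entries in $\mathfrak h$ and row vectors $\alpha_i$ in $\Lambda$ with $s_i^N=\alpha_ih$. Adjoin row vectors $u_i$ of variables and put
$$B=C[u_1,\ldots,u_n]/(s_1^N-u_1h,\ldots,s_n^N-u_nh),$$
mapping to $\Lambda$ by $u_i\mapsto\alpha_i$. At a point of $\Spec(B[1/s_i])$ some entry of $h$ is invertible. After inverting that entry, $C$ is smooth and $B$ is a polynomial ring over $C$. For the last claim take $n=1$ and $s_1=1$.
\end{proof}

\subsection{Standard presentations}
We now put a solution on the open slice into a form suitable for Newton's method.

\begin{lemma}\label{smooth-presentation}
Every smooth algebra $S$ is a retract of an algebra $S'=R[x]/(f)$ whose Jacobian matrix $\partial f/\partial x$ has a right inverse matrix over $S'$.
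\end{lemma}

\begin{proof}
Call an equivariant module \emph{free} if it is extended from a representation. The exact sequences below consist of finite projective modules, so they split equivariantly.

Choose a presentation of $S$, with conormal module $N$. Then $N\oplus\Omega_{S/R}$ is free. The algebra $S'=\Sym_S(N)$ is smooth, has $S$ as a retract, and its module of differentials $\Omega_{S'/R}\cong(\Omega_{S/R}\oplus N)\otimes_SS'$ is free. Choose a presentation of $S'$, with conormal module $N'$. Adjoining more variables, mapped to $0$, adds to $N'$ any prescribed free module. We may thus replace $N'$ by $N'\oplus\Omega_{S'/R}$, which is free.

So $S'=P/I$ with $P$ polynomial, and there is a vector $f_0$ whose entries lie in $I$ and form a basis of $I/I^2$. By Nakayama's lemma, the annihilator of $I/(f_0)$ is comaximal with $I$. It is a stable ideal, so it contains an invariant $u\in1+I$. Hence $S'=P[w]/(f)$ with $f=(f_0,uw-1)$. The entries of $f$ generate the conormal module of this presentation and their number is its rank, so they form a basis. An equivariant splitting of the conormal sequence gives the right inverse.
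\end{proof}

\begin{definition}\label{def-standard}
Let $t$ be a semi-invariant variable and $x$ be a vector of variables. A presentation $R[t,x]/(f,g)$ is \emph{standard} if there are an integer $c\ge1$ and matrices $a,b,e$ in $R[t,x]$ such that
\begin{equation}\label{standard}
t^cg=af,\qquad \frac{\partial f}{\partial x}\,b=t^c+e(f).
\end{equation}
Here $t^c$ on the right is a scalar matrix, and $e(f)$ is a square matrix that depends linearly on $f$ through $e$.
\end{definition}

\begin{lemma}\label{clear-denominators}
Let $A\to\Lambda$ be a map from a finitely presented algebra and $s\in\Lambda$ be a semi-invariant. If $A\to\Lambda[1/s]$ factors through a smooth algebra, then $A\to\Lambda$ factors through an algebra with a standard presentation $R[t,x]/(f,g)$, with $t\mapsto s$.
\end{lemma}

\begin{proof}
Write $A=R[x_0]/(g)$ and take $A\to S\to\Lambda[1/s]$ with $S$ smooth. By Lemma \ref{smooth-presentation}, we may assume that $S$ has a presentation in variables $x_1$ with right invertible Jacobian. Add the variables $x_0$, together with equations expressing their images in terms of $x_1$. We get $S=R[x_0,x_1]/(f_1)$, still with right invertible Jacobian, and $A\to S$ sends $x_0$ to $x_0$.

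Write the image of $x_1$ in $\Lambda[1/s]$ as $\xi/s^m$. Let $x=(x_0,x_2)$ with $x_2$ a new vector of variables of the same type as $\xi$. Map $R[t,x]\to\Lambda$ by $t\mapsto s$, $x_2\mapsto\xi$, and the given map on $x_0$. For large $m'$, the vector
$$f=t^{m'}f_1(x_0,x_2/t^m)$$
has entries in $R[t,x]$ and maps to $0$ in $\Lambda$. This gives $A\to R[t,x]/(f,g)\to\Lambda$. In $R[t^{\pm1},x]/(f)\cong S[t^{\pm1}]$, the vector $g$ vanishes and $\partial f/\partial x$ has a right inverse. Lifting these two facts to $R[t^{\pm1},x]$ and clearing denominators gives \eqref{standard}.
\end{proof}

\section{Proofs of the main results}

We first prove the slicing criterion, then Theorem \ref{main-global} in \S\ref{proof-global}, and finally Theorem \ref{main-equivariant} in \S\ref{proof-equivariant}.

\subsection{The lifting lemma}
The following blowup embeds a given algebra $C$, as a closed subscheme, into one that is smooth both where $C$ is and where a given element is invertible.

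\begin{lemma}[cf.\ {\cite[\S 3.2]{tang}}]\label{lifting-lemma}
Let $P$ be a polynomial algebra in finitely many variables, $r\in P$ be a semi-invariant, and $y$ be a vector in $P$. Let $W$ be a quasi-compact subset of the smooth locus of $C=P/(y)$. Then any matrix $K_0$ with $K_0y=0$ can be enlarged, by adding rows, to a matrix $K$ with $Ky=0$ such that
$$P'=P[z]/(rz-y,\;Kz)$$
has the following properties: $P'[1/r]=P[1/r]$, and $P'$ is smooth at every point of $W\subseteq\Spec(C)=\Spec(P'/(z))$.
\end{lemma}

\begin{proof}
The first property holds for every $K$ with $Ky=0$.

Let $\eta\in W$. As $C$ is smooth at $\eta$, there are entries of $y$, say $y_1,\ldots,y_m$, that generate $(y)$ near $\eta$ and have linearly independent differentials at $\eta$. For each other entry $y_j$ choose a relation
\begin{equation}\label{local-relation}
uy_j=\sum_{i\le m}\beta_{ji}y_i
\end{equation}
in $P$, with $u$ not vanishing at $\eta$. These choices also serve for all points near $\eta$, so finitely many relations serve for all of $W$. The relations among the entries of $y$ form a $G$-module. We can therefore choose $K$ so that its rows include those of $K_0$ and span all the chosen relations.

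Fix $\eta\in W$, and let $P_\eta$ be the local ring of $P$ there. We claim that
\begin{equation}\label{local-blowup}
P'\otimes_PP_\eta=P_\eta[z_1,\ldots,z_m]/(rz_1-y_1,\ldots,rz_m-y_m).
\end{equation}
The relations \eqref{local-relation} eliminate $z_j$ for $j>m$, and the equations $rz_j=y_j$ for $j>m$ then follow from those for $j\le m$. After this elimination, each row of $K$ imposes an equation $\sum_{i\le m}\gamma_iz_i=0$, where $\sum_{i\le m}\gamma_iy_i=0$ in $P_\eta$. The map $\Spec(P)\to\mathbb{A}^m_R$ given by $y_1,\ldots,y_m$ is smooth at $\eta$, hence flat there. So $(\gamma_i)$ is a combination of Koszul relations. On the right side of \eqref{local-blowup} we have $y_iz_l-y_lz_i=rz_iz_l-rz_lz_i=0$, so the equation holds automatically. This proves the claim.

At the point $\eta$, where $z=0$, the equations in \eqref{local-blowup} have differentials $r\,\mathrm dz_i-\mathrm dy_i$. These are linearly independent, so $P'$ is smooth at $\eta$.
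\end{proof}

\subsection{The desingularization lemma}
The blowup makes equations divisible by a power of $t$, but does not make them vanish. The next lemma corrects an approximate solution to an exact one. Its proof never cancels $t$ outside a polynomial ring.

\begin{lemma}[cf.\ {\cite[\S 3.3]{tang}}]\label{desing-lemma}
Let $A_1=R[t,x]/(f,g)$ be standard, with $c,a,b,e$ as in \eqref{standard}. Let $R[t,x]\to P'$ be a map of algebras, and let $\varphi,\psi$ be vectors in $P'$ with
$$f=t^{2c}\varphi,\qquad g=t^{2c}\psi,\qquad t^c\psi=a\varphi.$$
Let $\rho\colon P'\to\Lambda$ be a map with $\rho(\varphi)=0$. Then there are a finitely presented $P'$-algebra $B$, an extension $B\to\Lambda$ of $\rho$, and a map $A_1\to B$, such that:
\begin{itemize}
\item the composition $A_1\to B\to\Lambda$ sends $t,x$ to $\rho(t),\rho(x)$;
\item $P'\to B$ is \'etale at every point in the image of $\Spec(\Lambda)$.
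\end{itemize}
\end{lemma}

\begin{proof}
Let $u$ be a vector of variables such that $t^cu$ has the type of $x$. For a vector $h$ in $R[t,x]$, define a vector $\Delta h$ in $R[t,x,u]$ by
$$h(t,x+t^cu)=h+t^c\Delta h.$$
By Taylor expansion, $\Delta f=(\partial f/\partial x)u+t^cQ(u)$, where all terms of the vector $Q$ have degree at least $2$ in $u$. Substitute $x+t^cu$ in the identity $t^cg=af$, subtract the identity itself, and cancel $t^c$ in $R[t,x,u]$. We find
\begin{equation}\label{leibniz}
t^c\Delta g=a\,\Delta f+\Delta a\cdot(f+t^c\Delta f).
\end{equation}
Adjoin a vector $v$ of variables of the same type as $\varphi$, and put
$$B=P'[v]/(F),\qquad F=\varphi+v+t^ce(\varphi)v+Q(bv).$$
Now evaluate at $u=bv$ in $B$. By \eqref{standard},
$$\Delta f=\bigl(t^c+t^{2c}e(\varphi)\bigr)v+t^cQ(bv)=t^c(F-\varphi)=-t^c\varphi.$$
Hence $f+t^c\Delta f=0$. Then \eqref{leibniz} gives
$$t^c\Delta g=-t^ca\varphi=-t^{2c}\psi=-g,$$
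so $g+t^c\Delta g=0$ as well. Thus $t\mapsto t$ and $x\mapsto x+t^cbv$ define a map $A_1\to B$.

Since $\rho(\varphi)=0$, we can extend $\rho$ to $B$ by $v\mapsto0$, and the first property is clear. The square matrix $\partial F/\partial v$ maps to the identity over $\Lambda$, which gives the second.
\end{proof}

\subsection{The slicing criterion}
We now combine the two lemmas.

\begin{proposition}\label{slicing}
Let $\Lambda\to\Lambda'$ be a map of algebras and $s\in\Lambda$ be a semi-invariant. Assume one of the following:
\begin{enumerate}[(i)]
\item $\Lambda\to\Lambda'$ is the identity;
\item $\Lambda$ has bounded $s^\infty$-torsion, and $\Lambda/s^n\Lambda\to\Lambda'/s^n\Lambda'$ is bijective for all $n$.
\end{enumerate}
Let $T$ be a quasi-compact subset of $\Spec(\Lambda/s\Lambda)=\Spec(\Lambda'/s\Lambda')$ along which $\Lambda'$ is ind-smooth. Let $A\to\Lambda$ be a map from a finitely presented algebra such that $A\to\Lambda[1/s]$ factors through a smooth algebra. Then $A\to\Lambda$ has a factorization that is smooth along $\D(s)\cup T$.
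\end{proposition}

\begin{proof}
Take $A\to A_1=R[t,x]/(f,g)\to\Lambda$ as in Lemma \ref{clear-denominators}, with $c,a$ as in \eqref{standard}. Choose a factorization $A_1\to C\to\Lambda'$ that is smooth along $T$, and write
$$C=P/(y),\qquad P=R[t,x,w],\qquad y=(f,g,y').$$
Apply Lemma \ref{lifting-lemma} with $r=t^{2c}$, with $W$ the image of $T$, and with $K_0$ expressing the relation $t^cg-af=0$. We get $P'=P[z]/(t^{2c}z-y,Kz)$. Writing $z=(\varphi,\psi,z')$, we have $f=t^{2c}\varphi$, $g=t^{2c}\psi$ and $t^c\psi=a\varphi$ in $P'$.

Next we construct a map $\rho\colon P'\to\Lambda$ with these properties:
\begin{itemize}
\item on $t$ and $x$, it agrees with $A_1\to\Lambda$;
\item modulo $s$, its restriction to $P$ agrees with $P\to C\to\Lambda'$;
\item $\rho(\varphi)=0$, and $\rho(z)$ has entries in $s\Lambda$.
\end{itemize}
In case (i), take $P'\to P'/(z)=C\to\Lambda$. In case (ii), choose $m\ge1$ such that $s^m$ kills the $s^\infty$-torsion of $\Lambda$. Then $s$ is a nonzerodivisor on $s^m\Lambda$. Define $\rho$ on $t,x$ as required, and let $\rho(w)$ be a vector lifting the image of $w$ in $\Lambda'/s^{2c+m}\Lambda'=\Lambda/s^{2c+m}\Lambda$. The entries of $\rho(y)$ then lie in $s^{2c+m}\Lambda$. Let $\rho(z)$ be the unique vector with entries in $s^m\Lambda$ such that $s^{2c}\rho(z)=\rho(y)$. The vectors $\rho(K)\rho(z)$ and $\rho(\varphi)$ have entries in $s^m\Lambda$ and are killed by $s^{2c}$, since $Ky=0$ and $\rho(f)=0$. So both vanish, and $\rho$ is defined on $P'$ and has the stated properties.

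Lemma \ref{desing-lemma} now gives a factorization $A\to A_1\to B\to\Lambda$ with $B$ \'etale over $P'$ along the image of $\Spec(\Lambda)$. A point of $\D(s)$ maps into $\Spec(P'[1/t])=\Spec(P[1/t])$, and a point of $T$ maps into $W\subseteq\Spec(P'/(z))$. In both cases $P'$ is smooth at the image, and hence so is $B$.
\end{proof}

\begin{corollary}\label{slicing-corollary}
Let $\Lambda$ be an algebra.
\begin{enumerate}
\item\label{zariski} If $s_1,\ldots,s_n\in\Lambda$ are semi-invariants and every $\Lambda[1/s_i]$ is ind-smooth, then $\Lambda$ is ind-smooth along $\bigcup_i\D(s_i)$.
\item\label{formal} In case \textup{(ii)} of Proposition \ref{slicing}, if $\Lambda[1/s]$ and $\Lambda'$ are ind-smooth, then so is $\Lambda$.
\item\label{stalks} If $\O=\Lambda^G$ is Noetherian and $\Lambda\otimes_\O\O_\fq$ is ind-smooth for every prime $\fq\subset\O$, then $\Lambda$ is ind-smooth.
\item Theorem \ref{main-slicing} holds.
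\end{enumerate}
\end{corollary}

\begin{proof}
\begin{enumerate}
\item Induct on $n$, the case $n=0$ being trivial. Apply Proposition \ref{slicing}(i) with $s=s_n$ and $T=\V(s_n)\cap\bigcup_{i<n}\D(s_i)$.
\item Take $T=\V(s)$ and use Lemma \ref{shrinking}.
\item By Lemma \ref{shrinking}, it suffices to show that $\Lambda$ is ind-smooth along the preimage of every closed subset $Z\subseteq\Spec(\O)$. We use Noetherian induction, and may assume that $Z$ contains a point $\fq$. Let $A\to\Lambda$ be a map from a finitely presented algebra. The map $A\to\Lambda\otimes_\O\O_\fq$ factors through a smooth algebra. By compactness, so does $A\to\Lambda[1/s]$ for some $s\in\O\setminus\fq$. By induction, $\Lambda$ is ind-smooth along the preimage $T$ of $Z\cap\V(s)\subsetneq Z$. Now apply Proposition \ref{slicing}(i).
\item Take $G$ trivial. The first case follows from (\ref{zariski}) and Lemma \ref{shrinking}. The second follows from (\ref{formal}), with $\Lambda'$ the completion. \qedhere
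\end{enumerate}
\end{proof}

\subsection{Proof of the global theorem}\label{proof-global}
We use the multihomogeneous spectrum, cf.\ \cite{bs}, in the following simple case. A $\Z^n$-graded ring $C$ is \emph{strongly graded} if $1\in C_\gamma C_{-\gamma}$ for all $\gamma$ in a basis of $\Z^n$; equivalently, $\Spec(C)\to\Spec(C_0)$ is a $\Gm^n$-torsor. Suppose that finitely many homogeneous elements $s_i\in C$ are given and that each $C[1/s_i]$ is strongly graded. The spectra of the rings $C[1/s_i]_0$ then glue to a scheme, which we denote by $\Proj(C)$, and $\bigcup_i\D(s_i)\to\Proj(C)$ is a torsor. A graded map that preserves the $s_i$ induces an affine morphism, and $\Proj$ turns filtered colimits along such maps into limits.

\begin{proof}[Proof of Theorem \ref{main-global}]
Call a pair $(V,s)$ a \emph{chart} of $Y$ if $s$ is a section of a line bundle, $V\subseteq Y_s$ is an affine open, and $H^0(Y_s,\cL)\to H^0(V,\cL)$ is bijective for every line bundle $\cL$ on $Y$. Charts of $X$ are defined likewise. We first find:
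\begin{itemize}
\item charts $(U_j,\tau_j)$ covering $X$, with $\tau_j\in H^0(X,\cM_j)$, for $1\le j\le m$;
\item charts $(V_i,s_i)$ covering $Y$, for $1\le i\le n$, with $\pi(V_i)\subseteq U_{j(i)}$ and $s_i=\sigma_i\cdot\pi^*\tau_{j(i)}$ for some $\sigma_i\in H^0(Y,\cL_i)$.
\end{itemize}
In case (b), take the $U_j=X_{\tau_j}$ from an ample family on $X$. Take as the $V_i$ the affine opens $Y_\sigma\cap\pi^{-1}(U_j)$, where the $Y_\sigma$ come from an ample family on $Y$.

In case (a), both $X$ and $Y$ are regular. Let $U\subseteq X$ be any affine open. On the connected components that meet $U$, the codimension one part of the complement of $U$ is a Cartier divisor. Let $\tau$ be its canonical section, extended by zero on the other components. Then $X_\tau\setminus U$ has codimension at least $2$, so $(U,\tau)$ is a chart by normality. Do this for an affine cover $(U_j)$ of $X$. Do the same for an affine cover $(V_i)$ of $Y$ that refines $(\pi^{-1}(U_j))$, obtaining sections $\sigma_i$. As $V_i\subseteq Y_{s_i}\subseteq Y_{\sigma_i}$, the pair $(V_i,s_i)$ is a chart.

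Now let $G=\Gm^{m+n}$, and in multi-index notation put
$$R=\bigoplus_{\alpha\in\Z^m}H^0(X,\cM^\alpha),\qquad\Lambda=\bigoplus_{(\alpha,\beta)\in\Z^{m+n}}H^0(Y,\pi^*\cM^\alpha\otimes\cL^\beta).$$
By the definition of a chart, $R[1/\tau_j]$ and $\Lambda[1/s_i]$ are given by the same formulas with $X$ and $Y$ replaced by $U_j$ and $V_i$. They are thus strongly graded by $\Z^m$ and $\Z^{m+n}$ respectively. Put $\bar X=\Proj(R)$ and $\bar Y=\Proj(\Lambda)$. The natural maps $X\to\bar X$ and $Y\to\bar Y$ are compatible with $\pi$, and they map $U_j$ and $V_i$ isomorphically onto the standard affine opens. So they are \'etale morphisms of finite type between Noetherian schemes. In case (b) they are isomorphisms.

Fix $i$ and let $j=j(i)$. By Theorem \ref{popescu}, $\O(U_j)\to\O(V_i)$ is ind-smooth. Hence the graded ring $R[1/\tau_j]\otimes_{\O(U_j)}\O(V_i)$ is an ind-smooth algebra. The algebra $\Lambda[1/s_i]$ is a $\Gm^n$-torsor over it, so it is ind-smooth too. By Corollary \ref{slicing-corollary}(\ref{zariski}), $\Lambda$ is ind-smooth along $\bigcup_i\D(s_i)$.

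Choose a finitely presented algebra $A\to\Lambda$ with homogeneous lifts of the $\sigma_i$, and put $s_i=\sigma_i\tau_{j(i)}\in A$. After enlarging $A$, we may assume that each $A[1/s_i]$ is strongly graded. The finitely presented $A$-algebras $B$ with a map to $\Lambda$ form a filtered category with colimit $\Lambda$. By Lemma \ref{shrinking}, each object maps to one for which all $B[1/s_i]$ are smooth over $R$. Such objects therefore form a filtered cofinal subcategory, and over it
$$\bar Y=\lim_B\Proj(B)$$
with affine transition maps. The map $\O(U_{j(i)})\to R[1/\tau_{j(i)}]\to B[1/s_i]$ is smooth, and $B[1/s_i]$ is a torsor over $B[1/s_i]_0$. As smoothness is smooth local on the source, $\Proj(B)$ is smooth of finite type over $\bar X$.

It remains to pass from $\bar Y\to\bar X$ to $Y\to X$. By \cite[8.8.2, 17.7.8]{ega}, the map $Y\to\bar Y$ is the base change of an \'etale morphism of finite type $Y_B\to\Proj(B)$, for some $B$. Its base changes $Y_{B'}$ form a cofiltered system of smooth $\bar X$-schemes of finite type, with affine transition maps and limit $Y$. By \cite[8.14.2]{ega}, the $\bar X$-morphism $Y\to X$ factors through some $Y_{B'}$, and we restrict the system to the indices beyond $B'$. Since $X\to\bar X$ is \'etale, the resulting $X$-schemes are smooth.
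\end{proof}

\begin{proof}[Proof of Corollary \ref{main-corollary}]
As $k$ is perfect, $Y\to\Spec(k)$ is regular, so case (a) of the theorem applies. The last claim follows from \cite[8.14.2]{ega}.
\end{proof}

\subsection{Proof of the equivariant theorem}\label{proof-equivariant}
In this subsection $G$, $R$ and $\Lambda$ are as in Theorem \ref{main-equivariant}, and $\O=\Lambda^G$. By Lemma \ref{invariant-theory}, $R$ is of finite type over $R^G$, and so is excellent. We use Andr\'e's theorem \cite{andre}: a flat local map of Noetherian local rings with geometrically regular closed fiber is regular, provided that its source is excellent. In characteristic $0$, regular fibers are geometrically regular.

\begin{lemma}\label{completion-regular}
Suppose that $\O$ is local, and let $\O'$ be its completion along a proper ideal $J$. Then $\Lambda'=\Lambda\otimes_\O\O'$ is Noetherian and $R\to\Lambda'$ is regular.
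\end{lemma}

\begin{proof}
By Lemma \ref{invariant-theory}, $\Lambda'$ is Noetherian and has a largest proper stable ideal $\fn'$, which contains $J$. Let $\Sigma\subseteq\Spec(\Lambda')$ be the set of points at which $R\to\Lambda'$ is flat with regular fiber. Fix a prime $\mathfrak Q\supseteq\fn'$. Since $\Lambda/J^n\Lambda=\Lambda'/J^n\Lambda'$ for all $n$, the local ring $\Lambda'_{\mathfrak Q}$ has the same completion as a local ring of $\Lambda$. Hence $\mathfrak Q\in\Sigma$. By Andr\'e's theorem, all generizations of $\mathfrak Q$ lie in $\Sigma$.

Let $\mathfrak P\subset\Lambda'$ be any prime, and let $O$ be the image of the orbit map $G_{\kappa(\mathfrak P)}\to\Spec(\Lambda')$. The kernel of the corresponding ring map is a proper stable ideal, so it lies in $\fn'$. Thus $\mathfrak Q$ is in the closure of $O$. As the orbit map is quasi-compact, $\mathfrak Q$ is a specialization of a point of $O$, so $O$ meets $\Sigma$. Because $G$ is smooth, $\Sigma$ has the same preimage under the action map and under the projection $G\times\Spec(\Lambda')\to\Spec(\Lambda')$. Therefore $\mathfrak P\in\Sigma$.
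\end{proof}

\begin{lemma}\label{complete-case}
If $\O$ is a complete local ring, then $\Lambda$ is ind-smooth.
\end{lemma}

\begin{proof}
We will exhibit $\Lambda$ as a retract of an ind-smooth algebra $Q$.

Choose a vector that generates $\Lambda$ as an $\O$-algebra, giving a map $P=R[x]\to\Lambda$. The ring $P^G$ is of finite type over $R^G$, hence excellent. Complete it at the preimage of the maximal ideal of $\O$, and write the result as $\kappa_0[[u]]/J$ with $\kappa_0$ a coefficient field and $u$ a finite set of variables. In characteristic $0$, the image of $\kappa_0$ in $\O$ extends to a coefficient field $\kappa$ of $\O$. Let $\O'=\kappa[[u,w]]/J\kappa[[u,w]]$, with the variables $w$ mapping to generators of the maximal ideal of $\O$. We get a factorization
$$P^G\to\O'\to\O.$$
The second map is surjective. The first is flat with closed fiber $\kappa[[w]]$, so it is regular by Andr\'e's theorem, and ind-smooth by Theorem \ref{popescu}. Hence $Q=P\otimes_{P^G}\O'$ is an ind-smooth algebra that surjects onto $\Lambda$, say with kernel $\fa$. By Lemma \ref{invariant-theory}, $Q$ is Noetherian and $Q^G=\O'$. Let $\fN\supseteq\fa$ be its largest proper stable ideal, and put
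$$H=Q/\fN,\qquad Q_j=Q/(\fa\cap\fN^j)\quad(j\ge1).$$

We construct compatible maps of algebras $\sigma_j\colon\Lambda\to Q_j$, starting from the identity map $\Lambda=Q_1$. The kernel $M$ of $Q_{j+1}\to Q_j$ is a square-zero ideal and an equivariant $H$-module. Write $\Lambda=F/I$, where $F$ is the symmetric algebra over $R$ on a possibly infinite $G$-module. Lift $\sigma_j$ to a map of algebras $\tilde\sigma\colon F\to Q_{j+1}$. Its restriction to $I$ induces an equivariant $H$-linear map $I\otimes_FH\to M$. If we forget the action, $\Lambda$ is a filtered colimit of smooth $R$-algebras by Theorem \ref{popescu}, so
$$I\otimes_FH\longrightarrow\Omega_{F/R}\otimes_FH$$
is injective. By semisimplicity (Lemma \ref{invariant-theory}), our map extends equivariantly to $\Omega_{F/R}\otimes_FH$. This gives an equivariant $R$-derivation $\delta\colon F\to M$ that agrees with $\tilde\sigma$ on $I$. Then $\tilde\sigma-\delta$ induces the required $\sigma_{j+1}$.

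Let $E$ be a representation. The module $N=(Q\otimes_kE)^G$ is finite over the complete local ring $\O'$, and its submodules $N_j=((\fa\cap\fN^j)\otimes_kE)^G$ decrease to zero. By Chevalley's lemma, any given power of the maximal ideal times $N$ contains $N_j$ for large $j$. Since $N$ is complete and the $N_j$ are closed,
$$(Q\otimes_kE)^G=\lim_jN/N_j=\lim_j(Q_j\otimes_kE)^G.$$
As $\Lambda$ is a direct sum of representations, the $\sigma_j$ therefore come from an equivariant $k$-linear map $\sigma\colon\Lambda\to Q$. It is a map of algebras because $Q\to\prod_jQ_j$ is injective, and it is a section of $Q\to\Lambda$ because $\sigma_1$ is the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-equivariant}]
By Corollary \ref{slicing-corollary}(\ref{stalks}), we may assume that $\O$ is local. We induct on $d=\dim\O$, for all $\Lambda$ at once. Choose a system of parameters $s_1,\ldots,s_d$ of $\O$. For $0\le i\le d$, let $\O_i$ be the completion of $\O$ along $(s_1,\ldots,s_i)$, and let $\Lambda_i=\Lambda\otimes_\O\O_i$. By Lemma \ref{completion-regular}, each $\Lambda_i$ is Noetherian and regular over $R$. Its ring of invariants is $\O_i$, which is local of dimension $d$.

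The ring $\O_d$ is complete, so $\Lambda_d$ is ind-smooth by Lemma \ref{complete-case}. This settles the case $d=0$. Now let $1\le i\le d$ and suppose that $\Lambda_i$ is ind-smooth. The local rings of $\O_{i-1}[1/s_i]$ have dimension less than $d$. So $\Lambda_{i-1}[1/s_i]$ is ind-smooth, by the induction hypothesis and Corollary \ref{slicing-corollary}(\ref{stalks}). The map $\Lambda_{i-1}\to\Lambda_i$ is bijective modulo every power of $s_i$, and the Noetherian ring $\Lambda_{i-1}$ has bounded $s_i^\infty$-torsion. By Corollary \ref{slicing-corollary}(\ref{formal}), $\Lambda_{i-1}$ is ind-smooth. Descending on $i$, we conclude that $\Lambda_0=\Lambda$ is ind-smooth.
\end{proof}

\end{document}
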